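\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\mathbf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}

\title{Global smooth buoyant vortex rings and vortex pairs in an ideal fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global smooth solutions of finite energy to the inviscid Boussinesq system in $\R^2$ and $\R^3$ whose buoyancy is compactly supported and has positive integral. The same result holds for the variable-density Euler equations with gravity when the density contrast is small. The solutions are vortex pairs and vortex rings that rise and widen for all time, at the spreading rates predicted by Turner. Their kinetic energy tends to infinity, and in three dimensions the velocity and the vorticity grow like $t^{1/4}$ and $t^{1/2}$. Buoyancy forces opposite sides of the vortex to retreat from each other at an explicit rate. The resulting perturbation of the core is a Laplace transform in time, and we solve the equations by a contraction in an algebra of such transforms.
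\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We study the system
\begin{equation}\label{eq}
\begin{cases}
(1-\nu\rho)(\pa_tu+u\cdot\nabla u)+\nabla P=\rho\, e_d,\\
\pa_t\rho+u\cdot\nabla\rho=0,\qquad \operatorname{div}u=0,
\end{cases}
\qquad\text{in }\R^d,\quad d=2,3,
\end{equation}
where $u$ is the velocity, $\rho$ is the buoyancy and $\nu\in\R$ is a constant. For $\nu=0$ this is the inviscid Boussinesq system. For $\nu\ne0$ it is the exact Euler system for a fluid of density $1-\nu\rho$ under the gravity $-\nu^{-1}e_d$, with the hydrostatic pressure subtracted.

Smooth solutions exist locally in time; see \cite{ChaeNam,Danchin}. The planar Boussinesq system is globally regular once viscosity is added \cite{Chae,HouLi}. Without dissipation, singularities can form in domains with corners or boundaries \cite{EJ,ChenHou}, and in the plane under an external force \cite{CLM,Lain}. Stratification lengthens the life span of small solutions \cite{EW}. Kiselev, Park and Yao \cite{KPY} proved algebraic growth of the density gradient on the torus, and also of the vorticity in a strip. Their bounds hold for as long as the solution stays smooth, and it is not shown that this time is infinite.

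The global smooth solutions of \eqref{eq} with nonconstant $\rho$ that we are aware of are equilibria, travelling waves such as the vortex pairs of Cao, Lai and Qin \cite{CLQ}, and flows of infinite energy. None of them describes the basic situation of a localized mass of light fluid rising through fluid at rest. There is a structural reason. If $\rho$ and the vorticity are compactly supported and the energy is finite, then the vertical hydrodynamic impulse $\mathcal I$ (see \cite{Saffman}) obeys
\begin{equation}\label{impulse}
\frac{d\mathcal I}{dt}=\int_{\R^d}\rho .
\end{equation}
When $\int\rho\neq0$, such a solution cannot be steady, travelling or periodic. This leaves the following question: \emph{does \eqref{eq} have any global smooth solution of finite energy with compactly supported $\rho$ and $\int\rho\ne0$?} We show that it does.

\subsection{Buoyant vortex rings and pairs}
Turner \cite{T57,T60} argued that a buoyant vortex ring or pair keeps its circulation, so that it can absorb the impulse \eqref{impulse} only by widening. This predicts that the radius of a ring grows like $t^{1/2}$, and that the two members of a pair separate linearly in time. To our knowledge these laws have not been derived from \eqref{eq}.

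Our starting point is the work of Su, Su and Wang \cite{SSW} on water waves above a dipole of point vortices. They obtain global solutions because the dipole is forced to retreat from the surface. Its field there is analytic and decays at a known rate, so it can be treated as a perturbation. We apply this idea to the vortex itself. By \eqref{impulse}, a buoyant vortex must retreat from its own opposite side. In the limit each cross-section behaves like an isolated planar vortex.

The closest rigorous constructions concern homogeneous fluids. Zbarsky \cite{Zb} confined vortex patches near an expanding configuration of point vortices for all time. D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP1,DDMP2} built planar solutions with separating vortices by solving backward from $t=\infty$; their vorticity is continuous, and is controlled through the energy of the linearized Euler equation. For the global dynamics of homogeneous rings, see \cite{GHH,GJZ}. These works rely on the transport of vorticity, which fails for \eqref{eq}.

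\subsection{Main theorem}
Let $z$ be the vertical coordinate, $r$ the distance to the vertical axis, and $s=r^{d-1}/(d-1)$. We call a flow \emph{symmetric} if $u=u^ze_d+u^re_r$ and $\rho,u^z,u^r$ depend only on $(t,z,r)$. This means mirror symmetry if $d=2$, and axial symmetry without swirl if $d=3$. Set
\begin{equation}\label{xizeta}
\xi=r^{2-d}(\pa_zu^r-\pa_ru^z),\qquad
\zeta=r^{2-d}\big(\pa_z[(1-\nu\rho)u^r]-\pa_r[(1-\nu\rho)u^z]\big).
\end{equation}
For the Boussinesq system, $\zeta=\xi$.

\subsubsection{Core profiles}
We prescribe two real functions $w,\beta\in C_c^\infty([0,\infty))$ with the following properties.
\begin{enumerate}
\item Both are constant near $0$, and $w$ is nonincreasing.
\item The numbers $\Gamma=2\pi\int_0^\infty w$ and $B=2\pi\int_0^\infty\beta$ are positive.
\end{enumerate}
Given an amplitude $\delta>0$, define
\begin{equation}\label{R}
c=\frac{\delta B}{\Gamma},\qquad R(t)=\big((d-1)ct\big)^{\frac1{d-1}},\qquad \ell(t)=R(t)^{-\frac{d-2}2}.
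\end{equation}
Given also a height $Z(t)$, the \emph{core coordinates} on the half-plane $r>0$ are
\begin{equation}\label{core}
x_1=\ell^{-1}(z-Z(t)),\qquad x_2=\ell\,(s-ct).
\end{equation}
A bounded set in the variable $x$ lies within distance $O(\ell)$ of the point $(z,r)=(Z,R)$.

\begin{thm}[Main theorem]\label{main}
Let $d\in\{2,3\}$ and let $w,\beta$ be as above. There is $\delta_0>0$ with the following property. Let $\delta>0$ and $\nu\in\R$ satisfy $|\nu|\delta\le\delta_0$, and assume also $\delta\le\delta_0$ if $d=2$. Then there are $t_0\ge2$, a smooth function $Z$, and a symmetric solution of \eqref{eq} with
\[
(\rho,u)\in C^\infty\big([t_0,\infty);H^k(\R^d)\big)\ \text{ for all }k,\qquad 1-\nu\rho\ge\tfrac12,
\]
such that the following hold.

\smallskip
\noindent\textup{(i)} In the coordinates \eqref{core}, the functions $b=\rho/\delta$, $\xi$ and $\zeta$ are supported in a fixed disc. The function $b$ takes the same values as $\beta$, and $\int b\,dx=B$. There are $b_\infty,\zeta_\infty\in C_c^\infty(\R^2)$ such that, for every $k$,
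\begin{equation}\label{conv}
\norm{b(t)-b_\infty}_{C^k}+\norm{\zeta(t)-\zeta_\infty}_{C^k}\le C_k
\begin{cases}t^{-1},&d=2,\\ t^{-3/4}\log t,&d=3.\end{cases}
\end{equation}
If $d=3$, then $b_\infty=\beta(|x|^2/2)$ and $\zeta_\infty=w(|x|^2/2)$. If $d=2$, the limits differ from these functions by $O(\delta+|\nu|\delta)$ in every $C^k$.

\smallskip
\noindent\textup{(ii)} As $t\to\infty$,
\begin{align*}
d=2:&\quad Z=\frac{\Gamma}{4\pi c}\log t+O(1),&\norm{u}_{L^2}^2&=\frac{\Gamma^2}{\pi}\log t+O(1),\\
d=3:&\quad Z=\frac{3\Gamma}{16\pi c}R\log t+O(R),&\norm{u}_{L^2}^2&=\frac{3\Gamma^2}{4}R\log t+O(R).
\end{align*}

\noindent\textup{(iii)} If $d=3$, then
\[
\norm{u(t)}_{L^\infty}\approx\norm{\nabla\rho(t)}_{L^\infty}\approx t^{1/4},\qquad
\norm{\operatorname{curl}u(t)}_{L^\infty}\approx t^{1/2}.
\]
\end{thm}

\begin{rem}
For the three-dimensional Boussinesq system there is no smallness condition on $w,\beta,\delta$. When $\nu=0$, the scaling $(\lambda^2\rho(\lambda t),\lambda u(\lambda t))$ and a shift of time make the initial data as small as we wish in any $H^k$. Thus arbitrarily small data, with $0\le\rho_0\in C_c^\infty$, can produce global smooth solutions with unbounded kinetic energy, and in $\R^3$ with unbounded velocity and vorticity. In contrast with \cite{KPY}, the growth is unconditional and the rates are exact. For growth of the energy in the viscous system, see \cite{BS}.
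\end{rem}

\begin{rem}
The solutions form a family indexed by two arbitrary profiles. We do not claim that they are stable, or that an open set of initial data gives global solutions.
\end{rem}

\subsection{Difficulties and main new ideas}
Three obstacles separate this problem from the setting of \cite{SSW}.

\smallskip
\noindent\emph{1. Retreat does not make the forcing integrable.}
Let $\tau$ be time measured in turnover times of the core. For a ring, the curvature perturbs the core by a term of size $\tau^{-1/2}\log\tau$. For a pair, the buoyancy torque does not decay at all. We therefore use the form of the coefficients as well as their size. Each of them is a constant plus a Laplace transform $\int_0^\infty e^{-p\tau}\hat v(p)\,dp$, and such functions form a Banach algebra. Algebras of this kind are standard in Borel summation \cite{Costin,CT}. Duchon and Robert \cite{DR} used a related ellipticity in time for vortex sheets.

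\smallskip
\noindent\emph{2. No stability estimate is available for the core.}
On the function $e^{-p\tau}$, the transport operator $\pa_\tau+\Omega\pa_\theta$ of a rotating core acts as $-p+\Omega\pa_\theta$. For real $p$ this has no critical layer, and it gains an angular derivative on functions of zero mean. We use the level curves of $\rho$ as unknowns, as is done for the vorticity of rotating solutions in \cite{CCG}. Conservation of area and Kelvin's theorem then make every nonlinear term an angular derivative. So the zero mode never appears, and no derivative is lost. We only need to exclude spectrum on a real half-line.

\smallskip
\noindent\emph{3. Translations and higher derivatives.}
The translations of the core lie in the kernel at $p=0$. We remove them by adding an artificial drift proportional to the centre of vorticity. Its vertical part is a change of frame, and the impulse law forces its radial part to vanish. The contraction is performed at the level of continuous vorticity. All higher derivatives then follow from the freedom to relabel the level curves, by the parameter trick of Angenent \cite{Ang}.

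\subsection{Overall strategy of the proof}
In suitable coordinates, \eqref{eq} becomes
\[
\pa_\tau U+\pa_\theta\cN(U,\e(\tau))=0,
\]
where $U$ describes the core and $\e(\tau)\in\R^5$ is explicit and small. We prove that $\cN$ is holomorphic and that the linearized operator is invertible, uniformly in $p\ge0$. A fixed point gives $U$ on a half-line $\tau>T$. The height $Z$ and the growth rates are then read off from the conservation of energy.

\subsection{Outline of the paper}
Section \ref{s2} derives the core system. Section \ref{s3} states the existence result for this system and deduces Theorem \ref{main} from it. Section \ref{s4} treats the induced field, and Section \ref{s5} the linearized operator. Section \ref{s6} proves existence, smoothness and decay. The appendix contains the facts used about Laplace transforms.

\subsection{Notations}
We write $\T=\R/2\pi\mathbb Z$, and $A\approx A'$ if $A/A'$ stays between two positive constants. The bracket is $\{A,A'\}=\pa_zA\,\pa_sA'-\pa_sA\,\pa_zA'$. It equals $\pa_1A\,\pa_2A'-\pa_2A\,\pa_1A'$ in the coordinates \eqref{core}, which preserve area and orientation. The logarithmic potential is $Nv=-\frac1{2\pi}\log|\cdot|*v$. In Proposition \ref{prop} and Sections \ref{s4}--\ref{s6}, constants depend only on $w,\beta$ and the number of derivatives.

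\section{Preliminaries and formulation}\label{s2}

\subsection{Symmetric flows}
Let $\xi$ be smooth and compactly supported in $\{s>0\}$. The velocity given by the Biot--Savart law has a stream function $\Psi=\iint G\,\xi\,dz'ds'$, with
\begin{equation}\label{BS}
u^z=\pa_s\Psi,\qquad u^r=-r^{2-d}\pa_z\Psi,\qquad \xi=-r^{4-2d}\pa_z^2\Psi-\pa_s^2\Psi .
\end{equation}
Put $v=((r-r')^2+(z-z')^2)/(rr')$. The Green function is (see \cite{Saffman,FS})
\begin{equation}\label{G}
G=\frac1{4\pi}\log\frac{4+v}{v}\quad(d=2),\qquad
G=\frac{\sqrt{rr'}}{2\pi}\,\mathsf F(v)\quad(d=3),
\end{equation}
where $\mathsf F(v)=\int_0^\pi(2-2\cos\phi+v)^{-1/2}\cos\phi\,d\phi$. In terms of complete elliptic integrals, $\mathsf F=(2/k-k)\mathsf K(k)-(2/k)\mathsf E(k)$ with $k^2=4/(4+v)$. Their convergent expansions at $k=1$ \cite[19.12.1--2]{DLMF} give
\begin{equation}\label{F}
\mathsf F(v)=-\tfrac12\mathsf F_1(v)\log v+\mathsf F_2(v),\qquad \mathsf F_1(0)=1,
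\end{equation}
with $\mathsf F_1,\mathsf F_2$ holomorphic near $0$. The material derivative is $D_t=\pa_t+\{\cdot,\Psi\}$, and \eqref{xizeta} reads
\begin{equation}\label{zeta}
\zeta=\xi+\nu\big[\pa_z(\rho\, r^{4-2d}\pa_z\Psi)+\pa_s(\rho\,\pa_s\Psi)\big].
\end{equation}

\begin{lemma}\label{lem_red}
Let $\rho,\xi$ be smooth in $(t,z,s)$ and compactly supported in $\{s>0\}$, locally uniformly in $t$. Suppose that
\begin{equation}\label{red}
D_t\rho=0,\qquad D_t\zeta=\{\rho,\ z-\tfrac\nu2|u|^2\}.
\end{equation}
Then $(\rho,u)$ solves \eqref{eq}, it is smooth in time with values in every $H^k(\R^d)$, and the energy
\begin{equation}\label{energy}
\frac12\int_{\R^d}(1-\nu\rho)|u|^2-\int_{\R^d}\rho z
\end{equation}
is constant.
\end{lemma}

\begin{proof}
The vorticity in $\R^d$ is smooth, compactly supported and of integral zero. This gives the regularity of $u$. Let $u^\flat=u^zdz+u^rdr$, so that $\mathrm d((1-\nu\rho)u^\flat)=\zeta\,dz\wedge ds$. Since $D_t\rho=0$, the Lie derivative satisfies
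\[
(\pa_t+\mathrm{Lie}_u)\big((1-\nu\rho)u^\flat\big)=(1-\nu\rho)\big((\pa_tu+u\cdot\nabla u)^\flat+\tfrac12\,\mathrm d|u|^2\big).
\]
Apply $\mathrm d$ and use that the flow preserves $dz\wedge ds$. The second equation of \eqref{red} then says that $(1-\nu\rho)(\pa_tu+u\cdot\nabla u)-\rho e_d$ is curl-free. It is therefore a gradient in $L^2$. Pairing it with $u$ shows that \eqref{energy} is constant.
\end{proof}

\subsection{Core coordinates}
Let $\tau=t$ if $d=2$, and $\tau=R^3/(3c)$ if $d=3$. In both cases $dt/d\tau=\ell^2$. Define $\e=(\ve,\eta,\gamma,\sigma,\kappa)$ by
\[
\ve=\ell/R,\qquad \eta=(d-2)\,\ve\log\ve,\qquad \gamma=\delta\ell^3,\qquad \sigma=-\ell\dot\ell,\qquad\kappa=\nu\delta,
\]
where the dot denotes $d/dt$. Explicitly,
\begin{equation}\label{par}
\begin{aligned}
d=2:&\quad \ve=(c\tau)^{-1},&\gamma&=\delta,&\sigma&=0,\\
d=3:&\quad \ve=(3c\tau)^{-1/2},&\gamma&=\delta\ve,&\sigma&=(6\tau)^{-1}.
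\end{aligned}
\end{equation}
We have $r^{d-2}=\ell^{-2}q$ with $q=(1+2(d-2)\ve x_2)^{1/2}$. Write
\[
\langle V,V'\rangle_q=q^{-2}V_1V_1'+V_2V_2',\qquad |V|_q^2=\langle V,V\rangle_q .
\]

Let $\psi$ be $\ell^2\Psi$ up to an additive function of time. Then $|u|^2=\ell^{-2}|\nabla\psi|_q^2$, and \eqref{BS} and \eqref{zeta} become
\begin{equation}\label{ell}
\xi=-q^{-2}\pa_1^2\psi-\pa_2^2\psi,\qquad
\zeta=\xi+\kappa\big[\pa_1(bq^{-2}\pa_1\psi)+\pa_2(b\,\pa_2\psi)\big]=(1-\kappa b)\xi+\kappa\langle\nabla b,\nabla\psi\rangle_q .
\end{equation}
A fluid particle moves according to
\[
\dot x_1=\ell^{-1}(\pa_s\Psi-\dot Z)-(\dot\ell/\ell)x_1,\qquad
\dot x_2=-\ell(\pa_z\Psi+c)+(\dot\ell/\ell)x_2 .
\]
Multiplying by $\ell^2$ and using $c\ell^3=\gamma B/\Gamma$, we find that \eqref{red} is equivalent to
\begin{equation}\label{scaled}
\pa_\tau b+\{b,h\}=0,\qquad \pa_\tau\zeta+\{\zeta,h\}=\{b,\Phi\},\qquad \Phi=\gamma x_1-\tfrac\kappa2|\nabla\psi|_q^2,
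\end{equation}
with the Hamiltonian
\begin{equation}\label{htrue}
h=\psi-\ell\dot Z\,x_2+\tfrac B\Gamma\gamma x_1+\sigma x_1x_2 .
\end{equation}

\subsection{The field of the retreating vortex}
The next lemma says that the rest of the ring, or the other member of the pair, acts on the core through a holomorphic function of small parameters.

\begin{lemma}\label{lem_g}
Fix $\Lambda>0$. There are $\ve_0>0$, $C_d\in\R$, and bounded holomorphic functions $A_0,\dots,A_3$ of $(\ve,x,x')\in\C^5$, defined for $|\ve|<\ve_0$ and $|x|,|x'|<\Lambda$ and real at real points, with the following property. Put
\[
g(\ve,\eta;x,x')=-\frac{1+\ve A_1}{4\pi}\log\big[(x_1-x_1')^2+(1+\ve A_0)(x_2-x_2')^2\big]+\ve A_2+\eta A_3 .
\]
Then, for $0<\ve<\ve_0$, $\eta=(d-2)\ve\log\ve$ and real $x,x'$,
\[
\ell^2G=\frac1{2\pi}\log\frac1\ve+C_d+g(\ve,\eta;x,x').
\]
\end{lemma}

\begin{proof}
If $d=2$, then
\[
4\pi G=-\log|x-x'|^2+2\log\frac2\ve+\log\Big[\big(1+\tfrac\ve2(x_2+x_2')\big)^2+\tfrac{\ve^2}4(x_1-x_1')^2\Big].
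\]
If $d=3$, then $r=Rq$, $r-r'=2R\ve(x_2-x_2')/(q+q')$ and $z-z'=R\ve(x_1-x_1')$. Hence
\[
v=\frac{\ve^2}{qq'}\Big[(x_1-x_1')^2+\frac{4}{(q+q')^2}(x_2-x_2')^2\Big],\qquad \ell^2G=\frac{\sqrt{qq'}}{2\pi}\mathsf F(v).
\]
Insert \eqref{F}. The formula follows with $1+\ve A_0=4(q+q')^{-2}$, $1+\ve A_1=\sqrt{qq'}\,\mathsf F_1(v)$ and $A_3=-A_1/2\pi$.
\end{proof}

From now on we normalize $\psi(x)=\int g(\ve,\eta;x,x')\xi(x')\,dx'$.

\subsection{Level curves and basic unknowns}
Write $y=\sqrt{2a}\,(\cos\theta,\sin\theta)$, so that $dy=da\,d\theta$. Choose compact intervals
\[
I_0\Subset I_1\Subset I_2\Subset(a_-,a_+),\qquad a_->0,
\]
each contained in the interior of the next, with $w'$ and $\beta'$ supported in $I_0$. Let $\A=[a_-,a_+]\times\T$, let $D$ be the disc $\{a\le a_+\}$, and take $\Lambda=10\sqrt{a_+}$ in Lemma \ref{lem_g}. The unknown is a pair $U=(f,n)$ in the complex Banach space
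\[
E=\{(f,n)\in C^1(\A)\times C(\A):\ n=0\text{ for }a\notin I_2\}.
\]
Let $E_0$ be the subspace where $f$ and $n$ have zero mean in $\theta$ for every $a$. For $a<a_-$ we set $f(a,\theta)=af(a_-,\theta)/a_-$ and $n=0$. Define
\begin{equation}\label{X}
X=\sqrt{2(a+f)}\,(\cos\theta,\sin\theta),\qquad J=1+\pa_af .
\end{equation}
For small real $f$, the map $X$ is bi-Lipschitz on $D$ with Jacobian $J$. Our ansatz is
\begin{equation}\label{ansatz}
b\circ X=\beta(a),\qquad \zeta\circ X=w(a)+n/J,\qquad \xi\circ X=\varpi/J,
\end{equation}
with $b=\zeta=\xi=0$ outside $X(D)$. To determine $\varpi$, put, for $y\in\A$,
\[
\mathcal G\varpi(y)=\int_Dg(X(y),X(y'))\varpi(y')\,dy',\qquad
\mathcal V\varpi(y)=\int_D(\nabla_xg)(X(y),X(y'))\varpi(y')\,dy'.
\]
These are $\psi\circ X$ and $(\nabla\psi)\circ X$. Since $J(\nabla b)\circ X=\beta'(\pa_\theta X_2,-\pa_\theta X_1)$, the last expression for $\zeta$ in \eqref{ell} becomes the linear equation
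\begin{equation}\label{varpi}
(1-\kappa\beta)\varpi+\kappa\beta'\big\langle(\pa_\theta X_2,-\pa_\theta X_1),\mathcal V\varpi\big\rangle_q=wJ+n .
\end{equation}
Here and below $q$ is evaluated at $X$. Finally, define
\begin{align}
m&=\frac1\Gamma\int_DX\,(wJ+n)\,dy\in\C^2,\label{m}\\
\mathfrak h&=\mathcal G\varpi+m_1X_2-m_2X_1+\tfrac B\Gamma\gamma X_1+\sigma X_1X_2,\label{frakh}\\
\cN(U,\e)&=\Big(-\mathfrak h,\ \ -\frac{n\,\pa_a\mathfrak h}{J}-\beta'\big(\gamma X_1-\tfrac\kappa2|\mathcal V\varpi|_q^2\big)\Big).\label{N}
\end{align}
Lemma \ref{lem_hol} shows that $\cN$ is well defined, with values in $E$, for small $(U,\e)\in E\times\C^5$. The \emph{core system} is
\begin{equation}\label{sys}
\pa_\tau U+\pa_\theta\cN(U,\e(\tau))=0 .
\end{equation}
Compared with \eqref{htrue}, the Hamiltonian \eqref{frakh} contains the artificial term $-m_2X_1$. We will show that it vanishes.

\subsection{Laplace transforms}
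For a complex Banach space $Y$ and $T\ge2$, let $\cL_T(Y)$ be the space of functions
\[
v(\tau)=v_\infty+\int_0^\infty e^{-p\tau}\hat v(p)\,dp,\qquad \tau\ge T,
\]
where $v_\infty\in Y$, $\hat v$ is Bochner measurable, and
\[
\norm v_T=\norm{v_\infty}_Y+\int_0^\infty e^{-pT}\norm{\hat v(p)}_Y\,dp<\infty .
\]
The Laplace transform is injective, so $v$ determines $(v_\infty,\hat v)$ and $\cL_T(Y)$ is a Banach space. Its properties are collected in Lemma \ref{lem_L}.

\section{The core system}\label{s3}

\subsection{Solvability of the core system}
The following result is proved in Sections \ref{s4}--\ref{s6}.

\begin{proposition}\label{prop}
There is $r_*>0$ such that, for every $T\ge2$ and every real $\e\in\cL_T(\C^5)$ with $\norm\e_T\le r_*$, the system \eqref{sys} has a real solution $U[\e]=(f,n)\in\cL_T(E_0)$ with the following properties.
\begin{enumerate}
\item[(a)] $\norm{U[\e]}_T\le C\norm\e_T$, and $n=0$ for $a\notin I_0$.
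\item[(b)] The triple $W[\e]=(f,n,\varpi)$ is $C^\infty$ on $(T,\infty)\times I_1\times\T$.
\item[(c)] For two such functions $\e,\e'$, every $k$ and every $\tau>T$,
\[
\norm{W[\e](\tau)-W[\e'](\tau)}_{C^k(I_1\times\T)}\le C_k\norm{\e-\e'}_\tau .
\]
\item[(d)] If $\e$ is constant, so is $U[\e]$. If $\e=(0,0,0,0,\kappa)$ is constant, then $U[\e]=0$.
\end{enumerate}
\end{proposition}

\subsection{Return to the fluid equations}
Let $\e$ be given by \eqref{par}. Its limit is $\e_\infty=(0,0,\delta,0,\kappa)$ if $d=2$, and $\e_\infty=(0,0,0,0,\kappa)$ if $d=3$. By Lemma \ref{lem_L}(iii),
\begin{equation}\label{rate}
\norm{\e-\e_\infty}_T\le C(\delta)\begin{cases}T^{-1},&d=2,\\ T^{-1/2}\log T,&d=3.\end{cases}
\end{equation}
Choose $\delta_0$ so that $|\e_\infty|\le r_*/2$ and $\delta_0\norm\beta_{L^\infty}\le\frac12$. Then choose $T$ so large that $\norm{\e-\e_\infty}_T\le r_*/2$ and the disc $|x|<\Lambda$ lies in $\{s>0\}$ for $\tau\ge T$. Take $U=U[\e]$, and define $b,\zeta,\xi$ by \eqref{ansatz}.

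These functions are smooth in $(\tau,x)$ for $\tau>T$. Indeed, $X$ is a smooth diffeomorphism on $I_1\times\T$ by (a) and (b). Off $X(I_0\times\T)$ we have $\zeta=w$ and $\xi=w/(1-\kappa\beta)$, and all three functions are locally constant there. By \eqref{varpi}, the relations \eqref{ell} hold. Since $f$ and $n$ have zero mean, and since $\zeta-\xi$ is a divergence,
\begin{equation}\label{masses}
\int b\,dx=B,\qquad\int\zeta\,dx=\int\xi\,dx=\Gamma,\qquad\int x\,\zeta\,dx=\Gamma m .
\end{equation}

\begin{lemma}\label{lem_back}
The functions $b,\zeta$ satisfy \eqref{scaled} with
\[
h=\psi+m_1x_2-m_2x_1+\tfrac B\Gamma\gamma x_1+\sigma x_1x_2 .
\]
Moreover, $m_2\equiv0$.
\end{lemma}

\begin{proof}
We have $h\circ X=\mathfrak h$. Put $\Theta=-\pa_a\mathfrak h/J$. For a smooth function $A(\tau,x)$ and $\tilde A=A\circ X$, the chain rule gives
\[
(\pa_\tau A+\{A,h\})\circ X=\pa_\tau\tilde A+\Theta\,\pa_\theta\tilde A-\frac{\pa_\tau f-\pa_\theta\mathfrak h}{J}\,\pa_a\tilde A\qquad\text{on }I_1\times\T .
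\]
The last term vanishes by the first equation of \eqref{sys}. Taking $A=b$ gives the equation for $b$. Differentiating $\pa_\tau f=\pa_\theta\mathfrak h$ in $a$ gives $\pa_\tau J+\pa_\theta(J\Theta)=0$. Hence, by the second equation of \eqref{sys},
\[
(\pa_\tau+\Theta\pa_\theta)\Big(w+\frac nJ\Big)=\frac{\pa_\tau n+\pa_\theta(n\Theta)}J=\frac{\beta'\,\pa_\theta(\Phi\circ X)}J=\{b,\Phi\}\circ X .
\]
Off $X(I_0\times\T)$ both equations in \eqref{scaled} are trivial.

Now multiply the equation for $\zeta$ by $x_2$ and integrate by parts. Using \eqref{masses}, we get
\begin{align*}
\Gamma\frac{dm_2}{d\tau}&=-\int\zeta\,\pa_1h+\int b\,\pa_1\Phi\\
&=-\int\zeta\,\pa_1\psi+(1-\sigma)\Gamma m_2-\gamma B+\gamma B-\frac\kappa2\int b\,\pa_1|\nabla\psi|_q^2 .
\end{align*}
The kernel $G$ is symmetric and invariant under vertical translations, so $\int\xi\,\pa_1\psi=0$. As $q$ does not depend on $x_1$, the divergence form in \eqref{ell} then gives
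\[
-\int\zeta\,\pa_1\psi=\kappa\int b\,\langle\nabla\psi,\nabla\pa_1\psi\rangle_q=\frac\kappa2\int b\,\pa_1|\nabla\psi|_q^2 .
\]
Therefore $dm_2/d\tau=(1-\sigma)m_2$, with $0\le\sigma\le\frac12$. Since $m_2$ is bounded on $(T,\infty)$, it is zero.
\end{proof}

\subsection{Proof of the main theorem}
Let $t_0\geq 2$ correspond to a time $\tau>T$, and define $Z$ by $\dot Z=-m_1/\ell$ and $Z(t_0)=0$. By Lemma \ref{lem_back}, the function $h$ is now exactly \eqref{htrue}. Lemma \ref{lem_red} gives a solution of \eqref{eq} with the stated regularity, and $1-\nu\rho=1-\kappa b\ge\frac12$.

\smallskip
\noindent(i) Define $b_\infty,\zeta_\infty$ by \eqref{ansatz} from the constant solution $U[\e_\infty]$. Apply Proposition \ref{prop}(c) with $\e'=0$. It shows that $X$, its inverse, and $b,\zeta,\xi$ are bounded in every $C^k$ on the relevant sets, uniformly in time. Apply it again with $\e'=\e_\infty$ and use \eqref{rate}. Since $\tau\approx t^{3/2}$ for $d=3$, this gives \eqref{conv}. For $d=3$, part (d) gives $U[\e_\infty]=0$. For $d=2$, we compare $\e_\infty$ with $0$ in (c).

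\smallskip
\noindent(ii) Let $\omega_2=2$ and $\omega_3=2\pi$, so that the volume element is $\omega_d\,dz\,ds$. On the support of the vortex, $\psi$ and $\nabla\psi$ are bounded. By Lemma \ref{lem_g} and \eqref{masses},
\[
\norm u_{L^2}^2=\omega_d\iint\Psi\,\xi\,dz\,ds=\omega_d\,\ell^{-2}\Big(\frac{\Gamma^2}{2\pi}\log\frac1\ve+O(1)\Big).
\]
Moreover,
\[
\int\rho|u|^2=O(\ell^{-2}),\qquad \int\rho z=\omega_d\big(c\,\Gamma Z+O(\ell)\big).
\]
Conservation of \eqref{energy} yields $Z=\frac{\Gamma}{4\pi c}\ell^{-2}(\log\frac1\ve+O(1))$. Finally, $\log\frac1\ve=\log t+O(1)$ for $d=2$, and $\log\frac1\ve=\frac34\log t+O(1)$ for $d=3$.

\smallskip
\noindent(iii) The function $\xi$ is bounded, and has integral $\Gamma$ over a fixed disc in $x$. Hence $\norm{\operatorname{curl}u}_{L^\infty}=\sup r|\xi|\approx R$. Next, $\pa_z\rho=\delta\ell^{-1}\pa_1b$ and $\pa_r\rho=\delta\ell^{-1}q\,\pa_2b$, so $\norm{\nabla\rho}_{L^\infty}\approx\ell^{-1}$. The circulation of $u$ around a loop of length $O(\ell)$ enclosing the core is $\Gamma$, so $\norm u_{L^\infty}\gtrsim\ell^{-1}$. The support of the vorticity meets any ball of radius $\lambda$ in a set of volume $O(\min(\lambda^3,\lambda\ell^2))$. The Biot--Savart law therefore gives $\norm u_{L^\infty}\lesssim R\ell=\ell^{-1}$. Since $R\approx t^{1/2}$ and $\ell^{-1}=R^{1/2}$, the proof is complete.\qed

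\section{Bounds for the induced field}\label{s4}

For use in Section \ref{s6}, we let $\cN$ depend on further parameters $\mathbf r=(\alpha,\bar f,\tilde w,\tilde\beta)$. Here $\alpha\in\C$, and $\bar f,\tilde w,\tilde\beta$ are $C^1$ functions of $a$ supported in $I_2$. We replace \eqref{X} by
\[
X=\sqrt{2(a+\bar f+f)}\,\big(\cos(\theta+\alpha),\sin(\theta+\alpha)\big),\qquad J=1+\pa_a(\bar f+f).
\]
In \eqref{varpi}--\eqref{N} we replace $w,\beta$ by $w+\tilde w$, $\beta+\tilde\beta$, keeping the constants $\Gamma$ and $B$. Let $\mathcal P$ be the Banach space of all $\Pi=(\e,\mathbf r)$.

\begin{lemma}\label{lem_hol}
The maps $(U,\Pi)\mapsto\cN\in E$ and $(U,\Pi)\mapsto\varpi|_\A\in C(\A)$ are bounded and holomorphic on a ball about $0$ in $E\times\mathcal P$. They are real for real arguments.
\end{lemma}

\begin{proof}
The map $X-y:D\to\C^2$ has Lipschitz constant $O(\norm U+\norm\Pi)$, and $X\in C^1(\A)$ depends holomorphically on $(U,\Pi)$. On a small ball, the argument of the logarithm in $g(X(y),X(y'))$ thus differs from $|y-y'|^2$ by at most $\frac12|y-y'|^2$. Taking the principal branch, we get
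\[
|g(X(y),X(y'))|\le C\big(1+\big|\log|y-y'|\big|\big),\qquad |(\nabla_xg)(X(y),X(y'))|\le C|y-y'|^{-1}.
\]
Multiply these kernels by a smooth function of $|y-y'|/\lambda$ that vanishes for $|y-y'|\le\lambda$ and equals $1$ for $|y-y'|\ge2\lambda$. The truncated operators
\[
\mathcal G_\lambda:L^\infty(D)\to C^1(\A),\qquad \mathcal V_\lambda:L^\infty(D)\to C(\A)^2
\]
depend holomorphically on $(U,\Pi)$. By the two bounds, they converge in operator norm as $\lambda\to0$, with error $O(\lambda|\log\lambda|)$ uniformly on the ball. Hence $\mathcal G$ and $\mathcal V$ are bounded and holomorphic between the same spaces.

Consider the space of bounded measurable functions on $D$ that are continuous on $\A$. It contains the right side of \eqref{varpi}, and the operator on the left side is $\mathrm{Id}+O(|\kappa|)$ on it. A Neumann series gives $\varpi$ as a holomorphic function of $(U,\Pi)$. It follows that $\mathfrak h\in C^1(\A)$ is holomorphic. The second component of \eqref{N} is then holomorphic with values in $C(\A)$, and it vanishes for $a\notin I_2$.
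\end{proof}

Let $\psi_0=N[w(|y|^2/2)]$. This is a radial function, and we set
\[
\Omega(a)=-\pa_a\psi_0=\frac1{2a}\int_0^aw>0,\qquad \mu(a)=-w'(a)\ge0 .
\]
For a continuous function $v$ supported in $\A$, define
\[
M(v)=\frac1\Gamma\int y\,v\,dy,\qquad \mathcal Kv=Nv+M_1(v)\,y_2-M_2(v)\,y_1 .
\]

\begin{lemma}\label{lem_lin}
We have $\cN(0,0)=(-\psi_0,0)$, and $L=D_U\cN(0,0)$ is given by
\[
L(f,n)=\big(\Omega f-\mathcal K(\mu f+n),\ \Omega n\big).
\]
\end{lemma}

\begin{proof}
At $\Pi=0$ we have $\varpi=wJ+n$, and $g$ is the kernel of $N$. By Lemma \ref{lem_hol}, it suffices to differentiate pointwise along real lines $\lambda\mapsto\lambda U$. Let $\zeta_\lambda$ be given by \eqref{ansatz}. The label of a point $y$ solves $a+\lambda f(a,\theta)=|y|^2/2$, so
\[
\zeta_\lambda=\zeta_0+\lambda(\mu f+n)+o(\lambda)\quad\text{uniformly on }\R^2 .
\]
Therefore $m=\lambda M(\mu f+n)+o(\lambda)$, and
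\[
(N\zeta_\lambda)\circ X=\psi_0-\lambda\Omega f+\lambda N(\mu f+n)+o(\lambda).
\]
This gives the first component of $L$. The second follows because $-\pa_a\mathfrak h/J=\Omega$ at the origin.
\end{proof}

\section{Resolvent estimates}\label{s5}

The aim of this section is the following uniform bound.

\begin{proposition}\label{prop_res}
For every $p\ge0$ and $F\in E$, the equation
\begin{equation}\label{res}
-pU+\pa_\theta(LU+F)=0
\end{equation}
has a unique solution $U=\mathcal R(p)F\in E_0$, in the sense of distributions. The operators $\mathcal R(p):E\to E_0$ preserve real functions, and they are norm continuous and uniformly bounded on $[0,\infty)$.
\end{proposition}

We first treat the transport part.

\begin{lemma}\label{lem_T}
For $p\ge0$ and $F\in C(\A)$, the equation $-pv+\pa_\theta(\Omega v+F)=0$ has a unique continuous solution $v=T_pF$ of zero mean in $\theta$. On both $C(\A)$ and $C^1(\A)$, the operators $T_p$ are uniformly bounded and norm continuous in $p\ge0$. For $p>0$,
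\begin{equation}\label{Tlarge}
\norm{T_pF}_{C^1}\le Cp^{-1}\norm F_{C^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $k_\lambda(\vartheta)=\lambda e^{-\lambda\vartheta}/(1-e^{-2\pi\lambda})$ for $\lambda>0$, and $k_0=1/2\pi$. Put
\[
S_pF(a,\theta)=\int_0^{2\pi}k_{p/\Omega(a)}(\vartheta)F(a,\theta+\vartheta)\,d\vartheta .
\]
On the mode $e^{ij\theta}$, $j\neq0$, the operator $S_p$ is multiplication by $p/(p-ij\Omega)$, and it is the identity on the zero mode. Comparing Fourier coefficients gives uniqueness and
\[
T_p=-\Omega^{-1}(\mathrm{Id}-S_p),\qquad T_p=p^{-1}S_p\pa_\theta\quad(p>0).
\]
The functions $k_\lambda$ and
\[
\lambda\pa_\lambda k_\lambda=k_\lambda\Big(1-\lambda\vartheta-\frac{2\pi\lambda}{e^{2\pi\lambda}-1}\Big)
\]
are bounded and continuous on $\lambda\in[0,\infty)$ with values in $L^1(0,2\pi)$. The derivative $\pa_a$ acts on the kernel as $-(\Omega'/\Omega)\lambda\pa_\lambda$. Hence $S_p$ is uniformly bounded and norm continuous on $C(\A)$ and $C^1(\A)$, and all the claims follow.
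\end{proof}

Next let $Hf=\Omega f-N(\mu f)$. This operator is symmetric with respect to the measure $\mu\,dy$. Since $\mu y_j=-\pa_j[w(|y|^2/2)]$, we have $N(\mu y_j)=-\pa_j\psi_0=\Omega y_j$. Thus
\begin{equation}\label{Hy}
Hy_1=Hy_2=0 .
\end{equation}
For $k\ne0$, the Fourier expansion of the logarithm gives $H(v(a)e^{ik\theta})=(H_kv)e^{ik\theta}$, where
\[
H_kv=\Omega v-\int N_k(a,a')v(a')\mu(a')\,da',\qquad
N_k(a,a')=\frac1{2|k|}\Big(\frac{\min(a,a')}{\max(a,a')}\Big)^{|k|/2}.
\]
The following positivity goes back to Kelvin and Arnold; see \cite{GS}. We write $(\cdot,\cdot)_\mu$ for the inner product of $L^2(\mu\,da)$.

\begin{lemma}\label{lem_pos}
Let $v$ be continuous, $k\neq0$, and $(H_kv,v)_\mu=0$. If $|k|\ge2$, then $\mu v=0$. If $|k|=1$, then $v$ is a constant multiple of $\sqrt a$ on $\{\mu>0\}$.
\end{lemma}

\begin{proof}
By \eqref{Hy}, $\Omega(a)\sqrt a=\int N_1(a,a')\sqrt{a'}\mu(a')\,da'$. Hence
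\[
(H_{\pm1}v,v)_\mu=\frac12\iint N_1(a,a')\sqrt{aa'}\,\Big|\frac{v(a)}{\sqrt a}-\frac{v(a')}{\sqrt{a'}}\Big|^2\mu(a)\mu(a')\,da\,da' .
\]
This proves the case $|k|=1$. Applied to $|v|$, together with $0<N_k\le N_1/|k|$, it also gives $(H_kv,v)_\mu\ge(1-1/|k|)\int\Omega|v|^2\mu\,da$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_res}]
By Lemmas \ref{lem_lin} and \ref{lem_T}, equation \eqref{res} for $U\in E_0$ is equivalent to
\begin{equation}\label{tri}
n=T_pF_2,\qquad f+T_p\mathcal K(\mu f)=T_p(F_1-\mathcal Kn).
\end{equation}
The operator $T_p$ acts separately on each circle, so $n$ vanishes on every circle where $F_2$ does. The operator $\mathcal K$ maps $C(\A)$ to $C^1(\A)$. Since $\mu f$ is a compactly supported $C^1$ function on $\R^2$, the map $f\mapsto\mathcal K(\mu f)$ is bounded from $C^1(\A)$ to $C^2(\A)$. It is therefore compact on $C^1(\A)$.

We claim that $\mathrm{Id}+T_p\mathcal K\mu$ is injective. An element $f$ of its kernel has zero mean and, with $m=M(\mu f)$, satisfies
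\[
pf=\pa_\theta Hf-(m_1y_1+m_2y_2).
\]
Multiply by $\mu y_j$ and integrate. The term containing $H$ vanishes, by symmetry and \eqref{Hy}. Also $\int\mu y_iy_j\,dy=\Gamma\delta_{ij}$. We obtain $pm=-m$, so $m=0$.

The Fourier coefficients of $f$ now satisfy $pf_k=ikH_kf_k$. Take the inner product with $f_k$. Since $(H_kf_k,f_k)_\mu$ is real, the imaginary part gives $(H_kf_k,f_k)_\mu=0$. By Lemma \ref{lem_pos}, $\mu f_k=0$ for $|k|\ge2$. The same holds for $|k|=1$, because $m=0$ means that $(f_{\pm1},\sqrt a)_\mu=0$. Thus $\mu f=0$, and $f=-T_p\mathcal K(\mu f)=0$.

By the Fredholm alternative, $\mathrm{Id}+T_p\mathcal K\mu$ is invertible on $C^1(\A)$ for every $p\ge0$. It is norm continuous in $p$, and it tends to $\mathrm{Id}$ as $p\to\infty$ by \eqref{Tlarge}. Its inverse is therefore continuous and uniformly bounded. The solution of \eqref{tri} has zero mean because it lies in the range of $T_p$.
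\end{proof}

\section{Existence, smoothness and decay}\label{s6}

\subsection{The fixed point}

\begin{lemma}\label{lem_fix}
There are $r_0,r_1>0$, independent of $T\ge2$, with the following property. For $\Pi\in\cL_T(\mathcal P)$ with $\norm\Pi_T<r_1$, the equation
\begin{equation}\label{sysPi}
\pa_\tau U+\pa_\theta\cN(U,\Pi)=0,\qquad\tau>T,
\end{equation}
has exactly one solution $U\in\cL_T(E_0)$ with $\norm U_T\le r_0$. It satisfies $\norm U_T\le C\norm\Pi_T$. The map
\[
\mathcal S:\Pi\longmapsto(U,\varpi|_\A)\in\cL_T\big(E_0\times C(\A)\big)
\]
is holomorphic. Each of its derivatives is bounded on $\norm\Pi_T\le r_1/2$, uniformly in $T$.
\end{lemma}

\begin{proof}
Put $\mathcal Q(U,\Pi)=\cN(U,\Pi)-\cN(0,0)-LU$. By Lemmas \ref{lem_hol} and \ref{lem_L}(ii), $\mathcal Q$ acts as a bounded holomorphic map on a ball of $\cL_T(E\times\mathcal P)$, with radius and bound independent of $T$. Both $\mathcal Q$ and $D_U\mathcal Q$ vanish at the origin. On a smaller ball, Cauchy's estimates give
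\begin{equation}\label{Q}
\norm{\mathcal Q(U,\Pi)}_T\le C\big(\norm\Pi_T+\norm U_T^2\big),\qquad
\norm{D_U\mathcal Q(U,\Pi)}\le C\big(\norm\Pi_T+\norm U_T\big).
\end{equation}
Define
\[
\mathbf RF(\tau)=\mathcal R(0)F_\infty+\int_0^\infty e^{-p\tau}\mathcal R(p)\hat F(p)\,dp .
\]
By Proposition \ref{prop_res}, $\mathbf R:\cL_T(E)\to\cL_T(E_0)$ is bounded uniformly in $T$.

Since $\pa_\theta\cN(0,0)=0$, equation \eqref{sysPi} reads $\pa_\tau U+\pa_\theta(LU+\mathcal Q)=0$. By injectivity of the Laplace transform, it holds exactly when $(\hat U(p),\hat{\mathcal Q}(p))$ satisfies \eqref{res} for almost every $p$, and $(U_\infty,\mathcal Q_\infty)$ satisfies \eqref{res} with $p=0$. So \eqref{sysPi} is equivalent to
\[
U=\mathbf R\,\mathcal Q(U,\Pi).
\]
Choose first $r_0$ and then $r_1$ small. By \eqref{Q}, the right side is a contraction of the ball $\norm U_T\le r_0$, and the fixed point obeys $\norm U_T\le C\norm\Pi_T$. The iterates starting from $0$ are holomorphic in $\Pi$ and converge uniformly, so $U$ is holomorphic. The same holds for $\varpi$, by Lemmas \ref{lem_hol} and \ref{lem_L}(ii). The bounds on derivatives follow from Cauchy's estimates.
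\end{proof}

\subsection{Relabelling the level curves}
Let $\chi$ be a smooth real function supported in $I_2$ and equal to $1$ near $I_1$. Let $\varphi_\lambda$ be the flow of $\chi(a)\pa_a$. For small real $\lambda,\alpha$, set
\[
\mathbf r_{\lambda,\alpha}=(\alpha,\ \varphi_\lambda-\mathrm{id},\ w\circ\varphi_\lambda-w,\ \beta\circ\varphi_\lambda-\beta).
\]
This is a $C^\infty$ function of $(\lambda,\alpha)$ with values in the parameter space, and it vanishes at $(0,0)$. For a function $A$ of $(a,\theta)$, write $A^\sharp(a,\theta)=A(\varphi_\lambda(a),\theta+\alpha)$.

\begin{lemma}\label{lem_relabel}
There is $r_*\in(0,r_1/4)$ such that, if $\norm\e_T\le r_*$ and $\mathcal S(\e,0)=(f,n,\varpi)$, then
\begin{equation}\label{cov}
\mathcal S(\e,\mathbf r_{\lambda,\alpha})=(f^\sharp,\ \varphi_\lambda'n^\sharp,\ \varphi_\lambda'\varpi^\sharp)
\end{equation}
for all small $\lambda,\alpha$.
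\end{lemma}

\begin{proof}
Evaluate the objects of Section \ref{s4} at the unknown $(f^\sharp,\varphi_\lambda'n^\sharp)$ and the parameter $(\e,\mathbf r_{\lambda,\alpha})$. Since $a+\bar f+f^\sharp=(a+f)^\sharp$, the new $X$ and $J$ are $X^\sharp$ and $\varphi_\lambda'J^\sharp$. The new $\beta'$ and $wJ+n$ are $\varphi_\lambda'(\beta')^\sharp$ and $\varphi_\lambda'(wJ+n)^\sharp$.

Change variables in the integrals over $D$. We find that $\varphi_\lambda'\varpi^\sharp$ solves the new equation \eqref{varpi} and that $m$ is unchanged. The new $\mathfrak h$ and $\mathcal V\varpi$ are $\mathfrak h^\sharp$ and $(\mathcal V\varpi)^\sharp$. Hence the new $\cN$ is $(\cN_1^\sharp,\varphi_\lambda'\cN_2^\sharp)$, and $(f^\sharp,\varphi_\lambda'n^\sharp)$ solves \eqref{sysPi}.

For small $\lambda$, this pair lies in $\cL_T(E_0)$ and has norm at most $2\norm U_T\le Cr_*$. If $Cr_*\le r_0$, the uniqueness in Lemma \ref{lem_fix} gives \eqref{cov}.
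\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Let $W[\e]=\mathcal S(\e,0)$.

\smallskip
\noindent(a) The bound is part of Lemma \ref{lem_fix}. The iteration preserves real functions. It also preserves the condition that $n=0$ for $a\notin I_0$, by \eqref{N} and \eqref{tri}.

\smallskip
\noindent(b) For $a$ near $I_1$ and small $\lambda$, we have $\varphi_\lambda(a)=a+\lambda$. There \eqref{cov} reads
\[
W[\e](\tau,a+\lambda,\theta+\alpha)=\mathcal S(\e,\mathbf r_{\lambda,\alpha})(\tau,a,\theta).
\]
The right side is a $C^\infty$ function of $(\lambda,\alpha)$ with values in $\cL_T(C(\A)^3)$. Hence $W[\e]$ has derivatives of all orders in $(a,\theta)$ on $I_1\times\T$, and
\begin{equation}\label{der}
\pa_a^i\pa_\theta^jW[\e]=\pa_\lambda^i\pa_\alpha^j\mathcal S(\e,\mathbf r_{\lambda,\alpha})\big|_{\lambda=\alpha=0}\in\cL_T\big(C(I_1\times\T)^3\big).
\end{equation}
Elements of this space are smooth in $\tau>T$, which proves (b).

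\smallskip
\noindent(c) The iteration is the same in $\cL_T$ and in $\cL_\tau$, so we may use \eqref{der} with $T$ replaced by $\tau$. By Lemma \ref{lem_fix}, its right side is Lipschitz in $\e\in\cL_\tau$, with a constant independent of $\tau$. Evaluating at time $\tau$ and using Lemma \ref{lem_L}(i) gives (c).

\smallskip
\noindent(d) The iteration preserves constant functions. Let $\e=(0,0,0,0,\kappa)$ and $U=0$. Then $X=y$, $q=1$ and $m=0$, and \eqref{varpi} commutes with rotations. So $\varpi$ is radial and $\cN$ does not depend on $\theta$. Thus $U=0$ solves \eqref{sys}, and uniqueness gives $U[\e]=0$.\qed

\appendix
\section{The algebra of Laplace transforms}

\begin{lemma}\label{lem_L}
Let $Y,Y'$ be complex Banach spaces and $T\ge2$.
\begin{enumerate}
\item[(i)] If $v\in\cL_T(Y)$ and $\tau\ge T$, then $\norm{v(\tau)}_Y\le\norm v_\tau\le\norm v_T$. The function $v$ is smooth on $(T,\infty)$, with $\pa_\tau v=-\int_0^\infty pe^{-p\tau}\hat v(p)\,dp$.
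\item[(ii)] Let $\mathcal F$ be a holomorphic map from the ball of radius $\varrho$ in $Y$ to $Y'$, bounded by $C_0$. Then $v\mapsto\mathcal F\circ v$ is holomorphic from the ball of radius $\varrho/6$ in $\cL_T(Y)$ to $\cL_T(Y')$, and is bounded by $2C_0$. Its Taylor coefficients at $0$ are those of $\mathcal F$, acting pointwise in $\tau$.
\item[(iii)] For $j>0$ we have $\norm{\tau^{-j}}_T=T^{-j}$. Moreover, $\norm{\tau^{-1/2}\log\tau}_T\le CT^{-1/2}\log T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the definition and dominated convergence.

For (ii), a bounded multilinear map acts on Laplace transforms by convolution in $p$. Since $e^{-(p+p')T}=e^{-pT}e^{-p'T}$, it acts on $\cL_T$ with no larger norm. Write $\mathcal F(v)=\sum_j\mathcal F_j(v,\dots,v)$ with symmetric $j$-linear maps $\mathcal F_j$. Cauchy's estimate and polarization give
\[
\norm{\mathcal F_j}\le C_0\varrho^{-j}j^j/j!\le C_0(e/\varrho)^j .
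\]
For $\norm v_T\le\varrho/6$, the series therefore converges uniformly in $\cL_T(Y')$, with norm at most $C_0\sum_j(e/6)^j\le2C_0$. By (i), its value at time $\tau$ is $\mathcal F(v(\tau))$.

For (iii), the function $\tau^{-j}$ is the transform of a positive multiple of $p^{j-1}$, so its norm is its value at $T$. Differentiating in $j$ shows that $\tau^{-1/2}\log\tau$ is the transform of $p^{-1/2}(c_1+c_2\log p)$ for some constants $c_1,c_2$. The substitution $p\mapsto p/T$ gives the bound.
\end{proof}

\end{document}
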